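\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=.8in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sfp}{\mathsf{p}}
\newcommand{\del}{\partial}
\newcommand{\delbar}{\overline{\partial}}
\newcommand{\fl}{[\![\lambda]\!]}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\Sym}{Sym}
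\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Cok}{Cok}
\DeclareMathOperator{\Image}{Im}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\id}{id}
\newcommand{\pf}{\noindent{\bf Proof}\hspace{.1in}}
\newcommand{\qed}{\mbox{\rule{1.2mm}{3mm}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\begin{document}

\title{Barannikov-Kontsevich theorem without\\
an ambient K\"ahler metric or a global potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the $E_1$-degeneration for the formal twisted de Rham complex
of a holomorphic function on an arbitrary complex manifold,
provided that the critical set is compact and of Fujiki class $\cC$.
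Without the last condition, it can fail for a critical set of dimension two.
We extend the degeneration to singular intersections of complex Lagrangian
submanifolds, and to projective $(-1)$-shifted symplectic derived schemes.

\vspace{.1in}
\noindent
MSC: 14F40, 32S35, 32S30, 53D55, 14N35.
\end{abstract}

\section{Introduction}

\subsection{Twisted de Rham complexes}

Consider a holomorphic function $f$ on an $n$-dimensional complex manifold $X$,
and suppose that its critical set $\Cr(f)$ is compact.
The formal twisted de Rham complex
\[
 \Omega_X^{\bullet}\fl_f=(\Omega_X^{\bullet}\fl,\ \lambda d+df)
\]
is filtered by the powers of $\lambda$.
The resulting spectral sequence starts from the finite dimensional spaces
$H^{k}(X,(\Omega_X^{\bullet},df))$.
It degenerates at $E_1$ exactly when all the $\C\fl$-modules
$H^k(X,\Omega_X^{\bullet}\fl_f)$ are free \cite[Lemma 1.2]{Mochizuki-BK}.
We write $\phi_f$ for the perverse sheaf of vanishing cycles of $\Q_X[n]$,
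summed over the critical values. It lives on $\Cr(f)$.

\subsection{Earlier results and two questions}

For quasi-projective $X$ and algebraic $f$, the degeneration is a theorem of
Barannikov and Kontsevich. Other proofs are due to Sabbah \cite{Sabbah}
and to Ogus and Vologodsky \cite{OV}.
Mochizuki removed algebraicity and all conditions at infinity.

\begin{thm}[\cite{Mochizuki-BK}]
\label{thm;Mochizuki}
The $E_1$-degeneration holds if $\Cr(f)$ has a K\"ahler neighbourhood in $X$.
\hfill\qed
\end{thm}

The critical locus is the intersection of two Lagrangian submanifolds of $T^*X$,
namely the zero section and the graph of $df$.
A general Lagrangian intersection has this form only locally,
and so does a $(-1)$-shifted symplectic derived scheme \cite{PTVV,BBJ}.
Given an orientation, the local sheaves $\phi_f$ still glue to a perverse sheaf
\cite{BBDJS,Bussi}, and the twisted de Rham complex is replaced by a
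deformation quantization.
See \cite{BF,KoSo} for the role of these objects in the categorification of
intersection numbers and in holomorphic Floer theory.

\begin{question}
Is a condition on the space $\Cr(f)$ itself enough for the degeneration?
Does the degeneration survive when $f$ exists only locally?
\end{question}

Mladenov \cite{Mladenov} proved the degeneration for Lagrangians whose
intersection is smooth, compact and K\"ahler; see also \cite{Mladenov2}.
For singular intersections, Gunningham and Safronov \cite{GS} identified the
quantization with the perverse sheaf after inverting $\lambda$.
Pridham \cite{Pridham} did so for $(-1)$-shifted symplectic spaces.
Inverting $\lambda$ discards the torsion, which is what the question is about.

\subsection{Main results}

A compact complex space is of {\em class $\cC$} if every irreducible component
of its reduction is bimeromorphic to a compact K\"ahler manifold \cite{Fujiki}.
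Examples are compact analytic subsets of K\"ahler manifolds,
proper algebraic varieties, and all compact spaces of dimension at most one.

\begin{thm}
\label{thm;A}
Let $X$ be any complex manifold. If $\Cr(f)$ is compact and of class $\cC$,
then the $E_1$-degeneration holds for $\Omega_X^{\bullet}\fl_f$, and
$\dim H^k(X,(\Omega_X^{\bullet},df))=\dim H^{k-n}(\Cr(f),\phi_f)$ for all $k$.
\end{thm}

This contains Theorem \ref{thm;Mochizuki}.
Even a smooth K\"ahler critical set need not have a K\"ahler neighbourhood:
take the twistor family of a K3 surface over a disc $\{|t|<1\}$, and $f=t^2$.

By Theorem \ref{thm;A}, no hypothesis is needed when $\dim\Cr(f)\leq 1$.
Since the Hodge-to-de Rham spectral sequence of every compact complex surface
degenerates, one might expect the same when $\dim\Cr(f)=2$. This is false.

\begin{thm}
\label{thm;counter}
There is a holomorphic function $f$ on a complex fourfold such that $\Cr(f)$ is
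a union of three smooth compact surfaces and the $E_1$-degeneration fails.
\end{thm}

We turn to the second question.
Let $S$ be a holomorphic symplectic manifold of dimension $2n$.
Let $L,M\subset S$ be closed Lagrangian submanifolds with square roots
$K_L^{1/2},K_M^{1/2}$ of their canonical bundles,
and let $P$ be the associated perverse sheaf on $Z=L\cap M$.
Let $\cW$ be the canonical deformation quantization algebroid of $S$ over $\C\fl$.
Let $\cM_L,\cM_M$ be the canonical simple $\cW$-modules,
whose reductions modulo $\lambda$ are $K_L^{1/2},K_M^{1/2}$ \cite{DS,KS,GS}.

\begin{thm}
\label{thm;B}
Suppose that $Z=L\cap M$ is compact and of class $\cC$.
It may be singular and non-reduced.
Then the $\C\fl$-modules $\Ext^k_{\cW}(\cM_L,\cM_M)$ are free of finite rank, and
\[
 \dim\Ext^k_{\cO_S}\bigl(K_L^{1/2},K_M^{1/2}\bigr)=\dim H^{k-n}(Z,P)
 \qquad(k\in\ZZ).
\]
\end{thm}

\begin{thm}
\label{thm;C}
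Let $\bZ$ be a proper $(-1)$-shifted symplectic derived scheme over $\C$
which admits a closed immersion into a smooth variety,
for instance into a projective space.
Let $\cL$ be a square root of $\det\LL_{\bZ}$, and let $P$ be the associated
perverse sheaf on the classical truncation $Z$. Then
\[
 \dim H^k(\bZ,\cL)=\dim H^k(Z,P)\qquad(k\in\ZZ),
\]
and the cohomology groups of the canonical quantization of $\cL$
are free $\C\fl$-modules.
\end{thm}

The alternating sum of the right hand sides is the Donaldson-Thomas invariant
of $Z$ \cite{Behrend,BBDJS}. Thus Theorem \ref{thm;C} computes each cohomological
Donaldson-Thomas group by coherent cohomology.
Our proof uses the closed immersion, and we do not treat derived schemes
without one.

\subsection{Outline of the proof}

In each of Theorems \ref{thm;A}, \ref{thm;B} and \ref{thm;C},
let $\cQ_0$ be the coherent complex in the statement, suitably shifted.
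For any compact $Z$, we obtain a filtered $\cD$-module $\cN$ with underlying
perverse sheaf $P$, and the inequalities
\begin{equation}
\label{eq;sandwich}
 \dim H^k(Z,P)\leq \dim H^k(\cQ_0)\leq\dim H^k(\Gr^F\DR\cN).
\end{equation}
The first one follows from \cite{GS,Pridham} by semicontinuity, as in Mladenov's
argument for smooth intersections.
The second one is the main point. We show that Saito's microlocal
$V$-filtration does not depend on the local potential,
and that its graded sheaf computes $\Gr^F\DR\cN$ after the twist by the
orientation. Then we degenerate $\cQ_0$ along this filtration.
A related degeneration, along the $V$-filtration of a global function,
is used in \cite{Mochizuki-BK}.
If $Z$ is of class $\cC$, the two ends of (\ref{eq;sandwich}) agree by Hodge theory.

\section{Hodge modules of vanishing cycles}

\subsection{Supports of class $\cC$}

We use left $\cD$-modules. On a complex manifold $M$ of dimension $n$, we put
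$\DR\cN=\Omega_M^{\bullet}\otimes\cN[n]$, filtered by
$\Omega_M^{\bullet}\otimes F_{p+\bullet}\cN$.
The symbols $\Gr^F$ and $\Gr_V$ without an index denote the direct sum of all
graded pieces.
We call a filtered regular holonomic $\cD_M$-module $(\cN,F)$ with a rational
structure $P$ {\em graded polarizable} if $P$ has a finite filtration $W$ such that
each $\Gr^W_w$, with the induced $F$, is a polarizable Hodge module of weight $w$
\cite{Saito1}.

The following theorem was announced by Kashiwara and Kawai \cite{KK}.
For a proof, see \cite{Mochizuki-L2}, in particular \S1.1 and \S1.2 there.

\begin{thm}
\label{thm;KK}
Let $Y$ be a connected compact K\"ahler manifold. Let $\cN$ be a polarizable Hodge
module of weight $w$ with strict support $Y$, which is smooth outside a simple normal
crossing divisor. Then $R\Gamma(Y,\DR\cN)$ is a Hodge complex of weight $w$.
That is, $F$ is strict, and it defines a Hodge structure of weight $w+k$ on $H^k$.
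\hfill\qed
\end{thm}

We extend it by a standard reduction; compare \cite{Saito-Kahler}.

\begin{prop}
\label{prop;strict}
Let $(\cN,F,P)$ be graded polarizable on an arbitrary complex manifold $M$.
If its support is compact and of class $\cC$, then
$\dim H^k(M,\Gr^F\DR\cN)=\dim H^k(M,P)$ for all $k$.
\end{prop}
\pf
First let $\cN$ be pure of weight $w$. We show that $R\Gamma(M,\DR\cN)$ is a Hodge
complex of weight $w$. We may assume that $\cN$ has strict support $Z'$.
Closed analytic subsets inherit the class $\cC$ \cite{Fujiki},
so there is a bimeromorphic morphism $Y_0\to Z'$ from a compact K\"ahler manifold.
By Hironaka's Chow lemma and resolution, there is a projective bimeromorphic
morphism $g:Y\to Z'$ from a manifold, which factors through $Y_0$.
Then $Y$ is projective over $Y_0$, hence K\"ahler.
We may assume that, outside a simple normal crossing divisor of $Y$,
$g$ is an open embedding and $\cN$ is given by a variation of Hodge structure.
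This variation extends to a polarizable Hodge module $\cN_Y$ with strict support $Y$
\cite[Theorem 3.21]{Saito2}.

By the projective direct image theorem \cite[Theorem 5.3.1]{Saito1},
$g_+\cN_Y$ is strict, satisfies the relative hard Lefschetz theorem,
and $\cN$ is a direct summand of $\cH^0g_+\cN_Y$.
Deligne's splitting of a complex with a Lefschetz operator is functorial.
It therefore splits $g_+\cN_Y$ compatibly with both $F$ and the rational structure.
Hence $R\Gamma(M,\DR\cN)$ is a direct summand of $R\Gamma(Y,\DR\cN_Y)$,
and Theorem \ref{thm;KK} applies.

In general, the support being compact, $\Gr^F_p\DR\Gr^W_w\cN$ is acyclic for all but
finitely many $p$. So we may regard $F$ as a finite filtration of $R\Gamma(M,\DR\cN)$.
By the pure case, this is a mixed Hodge complex.
Its spectral sequence for $F$ degenerates at $E_1$ by \cite[8.1.9]{Deligne}.
\hfill\qed

\subsection{The microlocal $V$-filtration}

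Let $f$ be a holomorphic function on a complex manifold $U$ which vanishes on the set
$\Cr(f)$, and let $J$ be its Jacobian ideal.
Let $B_f=\cO_U[\del_t]$ be the direct image of $\cO_U$ by the graph embedding.
A vector field $\xi$ on $U$ acts on it by $D_{\xi}=\xi-\xi(f)\del_t$,
where $\xi$ differentiates the coefficients,
and $t(g\del_t^j)=fg\del_t^j-jg\del_t^{j-1}$.
Let $F_p$ consist of the polynomials of degree at most $p$.
Let $V^{\alpha}$ be the decreasing Kashiwara-Malgrange filtration,
with $\del_tt-\alpha$ nilpotent on $\Gr_V^{\alpha}$.
Locally its jumps lie in $\frac1m\ZZ$ for some $m$.
We use the following facts \cite{Saito1,Saito2}.
\begin{description}
\item[(V1)] We have $D_{\xi}V^{\alpha}\subset V^{\alpha}$,
 $\del_tV^{\alpha}\subset V^{\alpha-1}$ and $F_0\subset V^0$.
 The map $\del_t:\Gr_V^{\alpha}\to\Gr_V^{\alpha-1}$ is injective for $\alpha<1$.
\item[(V2)] The sheaves $F_pV^{\alpha}$ are coherent, $F$ is good on each
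 $\cD_U$-module $\Gr_V^{\alpha}$, and $tF_pV^{\alpha}=F_pV^{\alpha+1}$ for $\alpha>0$.
\item[(V3)] For $\cN_f=\bigoplus_{0\leq\alpha<1}\Gr_V^{\alpha}B_f$, we have
 $\DR\cN_f\simeq\phi_f\otimes\C$, compatibly with biholomorphisms and with
 products by a disc. The object $(\cN_f,F,\phi_f)$ is graded polarizable.
 On the unipotent and the non-unipotent part, $W$ is the monodromy filtration,
 shifted by constants depending only on $\dim U$.
 The polarizations are built from the monodromy and the Verdier self-duality
 of $\phi_f$.
\end{description}

Define $\kappa:B_f\to B_f$ by
$\kappa(\sum g_j\del_t^j)=\sum_{j\geq1}g_j\del_t^{j-1}$.
Since $b-\del_t\kappa(b)\in F_0\subset V^0$ for any $b\in B_f$, (V1) gives
\begin{equation}
\label{eq;kappa}
 \kappa(V^{\alpha-1})\subset V^{\alpha}\qquad(\alpha\leq1).
\end{equation}
For $p\geq0$, let $I_{p,\alpha}\subset\cO_U$ be the ideal of the coefficients of
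$\del_t^p$ in $F_pV^{\alpha}$. By (\ref{eq;kappa}) and (V1),
$I_{p+1,\alpha-1}=I_{p,\alpha}$ for $\alpha\leq1$. Hence we may define
\[
 V^{\beta}\cO_U=I_{p,\beta-p}\qquad\mbox{for any integer }p\geq\max(0,\beta-1).
\]
This is Saito's microlocal $V$-filtration.
It is decreasing, and $V^{\beta}\cO_U=\cO_U$ for $\beta\leq0$.
The next lemma is known \cite{Saito-microlocal,JKSY}; we include the short proof.

\begin{lem}
\label{lem;V}
\begin{enumerate}
\item[(i)] We have $J\,V^{\beta}\cO_U\subset V^{\beta+1}\cO_U$, and
 $\xi V^{\beta}\cO_U\subset V^{\beta-1}\cO_U$ for any vector field $\xi$.
\item[(ii)] The maps $\sum_{j\leq p}g_j\del_t^j\mapsto(-1)^pg_p$ give an isomorphism
 $\Gr^F\cN_f\simeq\Gr_V\cO_U$.
 The symbol of $\xi$ corresponds to the degree one operator $\xi(f)$.
\item[(iii)] Locally on $U$, we have $J\,V^{\beta}\cO_U=V^{\beta+1}\cO_U$
 for $\beta\gg0$.
\end{enumerate}
\end{lem}
\pf
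The operator $D_{\xi}$ maps $F_pV^{\alpha}$ to $F_{p+1}V^{\alpha}$ and multiplies the
top coefficient by $-\xi(f)$. The operator $\xi=D_{\xi}+\xi(f)\del_t$ maps
$F_pV^{\alpha}$ to $F_pV^{\alpha-1}$. This proves (i).
For $0\leq\alpha<1$ and $p\geq0$, both $\Gr^F_p\Gr_V^{\alpha}B_f$ and
$\Gr_V^{p+\alpha}\cO_U$ equal $I_{p,\alpha}/I_{p,>\alpha}$, which gives (ii).

Let $0<\alpha\leq1$. By (V2), $I_{p,\alpha+1}=fI_{p,\alpha}$, and
$\bigoplus_pI_{p,\alpha}/I_{p,\alpha+1}$ is locally finitely generated over
$\Sym\Theta_U$. Thus $I_{p+1,\alpha}=JI_{p,\alpha}+fI_{p+1,\alpha}$ for $p\gg0$.
Nakayama's lemma gives (iii) along $\Cr(f)$.
Elsewhere $J=V^{\beta}\cO_U=\cO_U$.
\hfill\qed

\vspace{.1in}
By (i), the ideal $J$ annihilates $\Gr_V\cO_U$ in degree zero,
$J/J^2$ acts in degree one, and vector fields act by commuting
$\cO_U$-linear operators of degree $-1$.

\subsection{Variation of the potential}

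Let $x_1,\ldots,x_n$ be coordinates on $U$, and let $Z\subset U$ be a closed complex
subspace with ideal $J$. Let $\Delta\ni0$ be a disc with coordinate $s$,
and let $\pr:U\times\Delta\to U$ be the projection.
Consider a holomorphic family $\varphi(x,s)=f_s(x)$ vanishing on
$Z_{\red}\times\Delta$. We write $\varphi_i=\del_i\varphi$ and
$\varphi_{ij}=\del_i\del_j\varphi$.
We assume that the $\varphi_i$ generate $J\cO_{U\times\Delta}$, and that
\begin{equation}
\label{eq;HJ}
 \del_s\varphi=-\sum a_{ij}\varphi_i\varphi_j
\end{equation}
for a symmetric matrix $a=(a_{ij})$ of holomorphic functions.
Put $\tau=\sum a_{ij}\varphi_{ij}$.
We shrink $U$ around a point of $Z$, and $\Delta$ around $0$, when necessary.

The vector field $\del_s+\sum a_{ij}\varphi_i\del_j$ kills $\varphi$,
and it is congruent to $\del_s$ modulo $J$.
Its flow gives local biholomorphisms $\Phi_s$ of $U$ with $\Phi_0=\id$ and
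\begin{equation}
\label{eq;flow}
 f_s\circ\Phi_s=f_0,\qquad \Phi_{s|Z}=\id_Z,\qquad
 \del_s\log\det d\Phi_s=\tau\ \mbox{ on }Z_{\red}.
\end{equation}
Isotopies of this kind are also used in \cite{BBDJS}.
We obtain isomorphisms $\Phi_{s*}:\phi_{f_0}\to\phi_{f_s}$ of perverse sheaves on $Z$.
By the Riemann-Hilbert correspondence, they define $\cD_U$-linear isomorphisms
$\iota_s:\cN_{f_0}\to\cN_{f_s}$.

\begin{prop}
\label{prop;family}
The ideals $V^{\beta}\cO_U$ attached to $f_s$ do not depend on $s$,
and the $\iota_s$ preserve $F$.
The maps $\Gr^F\iota_s$ are the restrictions of an isomorphism
$\pr^*\Gr^F\cN_{f_0}\simeq\pr^*\Gr_V\cO_U$, under which $\del_s$ on the left
corresponds to the operator
\begin{equation}
\label{eq;connection}
 \del_s+2\sum a_{ij}\varphi_i\del_j+\tau
\end{equation}
on the right.
\end{prop}
\pf
The map $(x,s)\mapsto(\Phi_s(x),s)$ transforms $f_0\circ\pr$ into $\varphi$ and
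preserves the slices $U\times\{s\}$. Hence $(\cN_{\varphi},F)$ and
$V^{\beta}\cO_{U\times\Delta}$ restrict on each slice to the corresponding objects
for $f_s$. This map is the identity on $Z\times\Delta$. So it gives
$\pr^{-1}\phi_{f_0}[1]\simeq\phi_{\varphi}$, and hence a $\cD$-linear isomorphism
$\iota:\pr^*\cN_{f_0}\simeq\cN_{\varphi}$ which restricts to the $\iota_s$.

Let us compute the action of $\del_s$ on $\cN_{\varphi}$.
On $B_{\varphi}$, put $D_i=\del_i-\varphi_i\del_t$ and
$D_s=\del_s-(\del_s\varphi)\del_t$. Expand
\[
 Q:=\sum D_i\,a_{ij}\,D_j=Q_2\del_t^2+Q_1\del_t+Q_0,
\]
where the $Q_k$ act on the coefficients. We have
\[
 Q_2=\sum a_{ij}\varphi_i\varphi_j,\qquad
 Q_1=-2\sum a_{ij}\varphi_i\del_j-\sum\del_i(a_{ij}\varphi_j).
\]
By (\ref{eq;HJ}), $D_s=\del_s+Q_2\del_t$. Therefore
\[
 R:=D_s-\kappa Q=\del_s-Q_1-\kappa Q_0.
\]
Let $0\leq\alpha<1$. The first expression and (\ref{eq;kappa}) show that $R$
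preserves $V^{\alpha}$, and agrees there with $D_s$ modulo $V^1$.
The second shows that $R$ preserves $F_p$, and acts on the top coefficient by
$\del_s-Q_1$. Consequently $D_s$ preserves $F_p\cN_{\varphi}$,
the operator $\del_s-Q_1$ preserves each $V^{\beta}\cO_{U\times\Delta}$,
and $D_s$ acts on $\Gr^F\cN_{\varphi}\simeq\Gr_V\cO_{U\times\Delta}$ by $\del_s-Q_1$.
This is (\ref{eq;connection}), because $\sum\del_i(a_{ij}\varphi_j)\equiv\tau$
modulo $J$.

By Lemma \ref{lem;V} (i), $Q_1$ preserves $V^{\beta}\cO_{U\times\Delta}$,
hence so does $\del_s$.
Now a coherent subsheaf of a pull back by $\pr$ which is stable under $\del_s$ is
itself a pull back: solving a linear differential equation in $s$ produces
local generators killed by $\del_s$.
We apply this to $V^{\beta}\cO_{U\times\Delta}$ and to $\iota^{-1}F_p\cN_{\varphi}$,
and obtain all the claims.
\hfill\qed

\section{Main theorems}

\subsection{Preliminary}

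\subsubsection{Critical atlases}

We isolate the structure common to the three theorems.
Let $M$ be a complex manifold of dimension $n$, and let $Z\subset M$ be a compact
complex subspace with ideal $J$. Put $T=\Theta_{M|Z}$.
Suppose that we are given the following data on $Z$.
\begin{itemize}
\item A vector bundle $E$ of rank $n$ with a surjection $\epsilon:E^{\vee}\to J/J^2$.
 We write $\rho:T\to E$ for the map whose transpose is
 $\rho^{\top}=d\circ\epsilon:E^{\vee}\to T^{\vee}$.
\item An extension $0\to E^{\vee}\to\cS\stackrel{\se}{\to}E\to0$, and a morphism
 $\sfp:\cS\to T^{\vee}$ whose restriction to $E^{\vee}$ is $\rho^{\top}$.
\item A line bundle $\cL$ with an isomorphism
 $\cL^{\otimes2}\simeq K_{M|Z}\otimes\det E$.
\end{itemize}
The map $\epsilon$ also induces $\epsilon:E^{\vee}\otimes E^{\vee}\to J^2/J^3$.

\begin{df}
\label{df;atlas}
A chart on an open set $U\subset M$ is a pair $(f,r)$.
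Here $f$ is a holomorphic function on $U$ with Jacobian ideal $J$ which vanishes on
$Z_{\red}$, and $r:E\to\cS$ is a splitting of $\se$ on $Z\cap U$.
We require that $c=\sfp\circ r:E\to T^{\vee}$ is invertible, and that
$\epsilon(c^{\top}\xi)\equiv\xi(f)$ modulo $J^2$ for all vector fields $\xi$.

Two charts $(f,r)$, $(f',r')$ are compatible if $\mu=r'-r:E\to E^{\vee}$ is symmetric
and $f'-f\equiv\frac12\epsilon(\mu)$ modulo $J^3$.
A critical atlas consists of the above data and pairwise compatible charts
covering $Z$.
\end{df}

In a chart, the Hessian matrix of $f$ on $Z$ is $\Hess=c\rho=\rho^{\top}c^{\top}$.
Write an element of $\cS$ as $r(q)+w$ with $q\in E$ and $w\in E^{\vee}$, and set
\[
 \eta=\sfp(r(q)+w)\in T^{\vee},\qquad v=-(c^{\top})^{-1}w\in T.
\]
Then
\begin{equation}
\label{eq;coordinates}
 cq=\eta+\Hess\cdot v.
\end{equation}
Thus both $(q,v)$ and $(\eta,v)$ are fibre coordinates on $\cS$.
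Only $v$ depends on the chart.

\begin{lem}
\label{lem;join}
Let $(f,r)$ and $(f',r')$ be compatible charts around $z\in Z$. For $s$ outside a finite
subset of $\C\setminus\{0,1\}$, the pair
$(f_s,r_s)=(f+s(f'-f),\,r+s\mu)$ is a chart around $z$.
Locally in $s$, the family $\varphi=f_s$ satisfies {\rm(\ref{eq;HJ})} for a symmetric
matrix $a$ such that
\begin{equation}
\label{eq;variation}
 \del_s\log\det c_s=-2\tau,\qquad \del_sv=-2a\eta
\end{equation}
on the complex space $Z$.
\end{lem}
\pf
Choose a frame of $E^{\vee}$, and lift its image under $\epsilon$ to generators
$h=(h_1,\ldots,h_n)$ of $J$. We can lift $\mu$ to a symmetric matrix on $U$ with
$f'-f=\frac12h^{\top}\mu h$, by absorbing the error in $J^3$ into the lift.
Likewise, we lift $c,c'$ so that $df=ch$ and $df'=c'h$.
Then $df_s=c_sh$ with $c_s=c+s(c'-c)$, and $c_s=\sfp\circ r_s=c+s\rho^{\top}\mu$ on $Z$.
The polynomial $\det c_s(z)$ does not vanish at $s=0,1$.
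Away from its zeros we obtain charts, and (\ref{eq;HJ}) holds with
$\mu=-2c_s^{\top}a\,c_s$.

We omit the index $s$, and denote $\del_s$ by a dot. On $Z$ we have
$\dot{c}c^{-1}=\rho^{\top}\mu c^{-1}=-2\Hess\cdot a$. Its trace is $-2\tau$.
At a fixed point of $\cS$, we have $\dot{w}=-\mu q=2c^{\top}a\,cq$. Hence
\[
 \dot{v}=-(c^{\top})^{-1}\dot{w}-(\dot{c}c^{-1})^{\top}v
 =-2a(cq-\Hess\cdot v)=-2a\eta.
\]
\hfill\qed

\subsubsection{The perverse sheaf}
\label{subsection;perverse}

The functions of an atlas agree modulo $J^2$, so they make $Z$ a d-critical locus in
the sense of Joyce \cite{Joyce}. Its canonical bundle is a line bundle on $Z_{\red}$,
identified with $K_M^{\otimes2}$ in each chart.
If a biholomorphism $\Phi$ satisfies $\Phi_{|Z}=\id$ and $f'\circ\Phi=f$, the
identification for $f$ is $(\det d\Phi)^2$ times that for $f'$.
By (\ref{eq;flow}) and (\ref{eq;variation}), the maps
$\id\otimes\det c:K_M\otimes\det E\to K_M^{\otimes2}$ obey the same rule along the
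families of Lemma \ref{lem;join}. Hence the canonical bundle is
$(K_M\otimes\det E)_{|Z_{\red}}$, and $\cL$ is an orientation.

By \cite[Theorem 6.9]{BBDJS}, we obtain a rational perverse sheaf $P$ on $Z$ with the
following properties.
\begin{description}
\item[(P1)] A chart $(f,r)$, together with an isomorphism $\sigma:\cL\to K_{M|Z}$
 such that $\sigma^{\otimes2}=\id\otimes\det c$, determines an isomorphism
 $\gamma_{f,\sigma}:P\to\phi_f$. We have $\gamma_{f,-\sigma}=-\gamma_{f,\sigma}$.
\item[(P2)] If $\Phi$ is as above and $\sigma=(\det d\Phi)\sigma'$ on $Z_{\red}$, then
 $\gamma_{f',\sigma'}=\Phi_*\circ\gamma_{f,\sigma}$.
\end{description}
The isomorphism class of $P$ does not depend on conventions.
Indeed, $Z$ is compact, so two identifications of $\cL^{\otimes2}$ with the canonical
bundle differ by a locally constant function, which has a square root.
Replacing every $f$ by $-f$ is also harmless, because a half turn identifies
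$\phi_f$ with $\phi_{-f}$ compatibly with the maps $\Phi_*$.

\subsection{A refined statement}

For a vector bundle $E'$ on $Z$ and a $\Sym E'^{\vee}$-module $\cG'$, let
$\Kos_{E'}(\cG')=\bigwedge^{-\bullet}E'^{\vee}\otimes\cG'$ be the Koszul complex.
It represents $\cO_Z\otimes^L_{\Sym E'^{\vee}}\cG'$.
For a surjection $\pi:E''\to E'$, put
$\pi^*\cG'=\Sym E''^{\vee}\otimes_{\Sym E'^{\vee}}\cG'$. By flatness,
\begin{equation}
\label{eq;Koszul}
 \Kos_{E''}(\pi^*\cG')\simeq\Kos_{E'}(\cG').
\end{equation}

\begin{thm}
\label{thm;refined}
Suppose that we are given a critical atlas. Let $\cN$ be the regular holonomic
$\cD_M$-module associated with $P$.
\begin{enumerate}
\item[(i)] The microlocal $V$-filtrations of the charts glue to a filtration
 $V^{\beta}\cO_M$. Thus $\cG=\Gr_V\cO_M$ is a $\Sym E^{\vee}$-module through
 $\epsilon$.
\item[(ii)] The Hodge filtrations of the charts glue to a filtration $F$ of $\cN$,
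 and $(\cN,F,P)$ is graded polarizable.
\item[(iii)] There is an isomorphism
 $\Kos_E(\cL\otimes\cG)\simeq\Gr^F\DR\cN$ in the derived category.
\end{enumerate}
\end{thm}
\pf
Each pair $(f,r)$, with a choice of $\sigma$, defines the ideals $V^{\beta}$ and,
through $\gamma_{f,\sigma}$, an isomorphism $\cN\simeq\cN_f$.
We compare two charts near a point $z$ by the family of Lemma \ref{lem;join}.
Its parameter space is connected, so it suffices to let $s$ vary in a small disc,
which we recentre at $0$. Choose $\sigma_s$ holomorphically in $s$.
By (\ref{eq;variation}),
\begin{equation}
\label{eq;sigma}
 \del_s\sigma_s=-\tau\sigma_s.
\end{equation}
By (\ref{eq;flow}), $\sigma_0=(\det d\Phi_s)\sigma_s$ on $Z_{\red}$. So (P2) shows that
the transition map $\cN_{f_0}\to\cN_{f_s}$ is $\iota_s$.
Proposition \ref{prop;family} now gives (i) and the gluing of $F$.
The transition maps of $P$ are locally composites of maps $\pm\Phi_*$.
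They preserve the monodromy and the self-duality.
By (V3), the weight filtrations and the polarizations glue.
This proves (ii), because the conditions defining a polarized Hodge module
are local.

We have $\Gr^F\DR\cN=\Kos_{T^{\vee}}(K_M\otimes\Gr^F\cN)$, and both $\se$ and $\sfp$
are surjective. By (\ref{eq;Koszul}), (iii) follows once we construct an isomorphism
of $\Sym\cS^{\vee}$-modules
\[
 \Psi:\cL\otimes\se^*\cG\longrightarrow K_M\otimes\sfp^*\Gr^F\cN.
\]
In a chart, $\se^*\cG=\cG[v_1,\ldots,v_n]$, where the coordinate $(cq)_k$ acts on
$\cG$ by $f_k=\del_kf$. By Lemma \ref{lem;V} (ii), also
$\sfp^*\Gr^F\cN\simeq\cG[v_1,\ldots,v_n]$, where now $\eta_k$ acts by $f_k$. We set
\[
 \Psi=\sigma\otimes\exp(v\cdot\del),\qquad v\cdot\del=\sum v_j\del_j.
\]
The exponential is finite on each section, because the $\del_j$ lower the degree.
It is invertible, and independent of the coordinates on $M$.
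On $\cG$, the commutator $[\del_j,f_k]$ is the function $f_{kj}=\del_j\del_kf$,
which commutes with all $\del_l$. Hence
\[
 \exp(v\cdot\del)\,f_k=\Bigl(f_k+\sum_jf_{kj}v_j\Bigr)\exp(v\cdot\del).
\]
By (\ref{eq;coordinates}), this says that $\Psi$ is $\Sym\cS^{\vee}$-linear.
Replacing $\sigma$ by $-\sigma$ also changes the sign of $\cN\simeq\cN_f$,
so it does not change $\Psi$.

It remains to show that $\Psi_s$ is constant in our family.
The pull back of $\sfp^*\Gr^F\cN$ to $Z\times\Delta$ carries the trivial connection in
the direction $s$. We express it in the identification with
$(\pr^*\cG)[v_1,\ldots,v_n]$ given by the varying chart.
It acts on $\pr^*\cG$ by (\ref{eq;connection}).
It acts on the $v_j$ by $\del_sv_j=-2\sum_ia_{ij}\eta_i$,
and $\eta_i$ acts by $\varphi_i$. So it equals
\[
 \nabla=\del_s+\tau+2\sum a_{ij}\varphi_i\Bigl(\del_j-\frac{\del}{\del v_j}\Bigr),
\]
where $\del_s$ is taken with $v$ fixed.
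Let $\ell$ and $g$ be local sections of $\cL$ and $\cG$, independent of $s$.
The operators $\del_j-\del/\del v_j$ kill $\exp(v\cdot\del)g$.
Together with (\ref{eq;sigma}), this gives
\[
 \nabla\bigl(\sigma_s(\ell)\otimes\exp(v\cdot\del)g\bigr)=0.
\]
Thus $\Psi_s(\ell\otimes g)$ is independent of $s$.
The sections $\ell\otimes g$ generate the source over $\Sym\cS^{\vee}$,
so $\Psi_s$ is independent of $s$, and the local isomorphisms glue.
\hfill\qed

\subsection{Construction of atlases}

\subsubsection{Lagrangian intersections}
\label{subsection;Lagrangian}

Let $L,M$ be Lagrangian submanifolds of $(S,\omega)$ with compact intersection $Z$.
Let $I\subset\cO_S$ be the ideal of $L$, so that $J=I\cO_M$.
We take $E=N_{L/S|Z}$ with the natural $\epsilon$, and $\cS=\Theta_{S|Z}$.
We identify $E^{\vee}$ with $\Theta_{L|Z}\subset\cS$ by $\xi\mapsto\omega(\xi,\cdot)$,
and we let $\sfp(\xi)$ be the restriction of $\omega(\xi,\cdot)$ to $\Theta_M$.
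Note that $\det E=K_{L|Z}$.
In Theorem \ref{thm;B}, we take $\cL=(K_L^{1/2}\otimes K_M^{1/2})_{|Z}$.

Around each point of $Z$, choose coordinates $(x,y)$ with
$\omega=\sum dy_i\wedge dx_i$, such that $L=\{y=0\}$ and the fibres of $x$ are
transverse to $M$. Put $\theta=\sum y_idx_i$.
Then $\theta_{|M}=df$ for a function $f$ vanishing on $Z_{\red}$.
Let $r$ be the splitting spanned by the $\del/\del y_i$.
The map $c$ sends $\del/\del y_i$ to $dx_i$, and $\epsilon(dy_i)=\del_if$.
So $(f,r)$ is a chart.

\begin{lem}
\label{lem;Lagrangian}
Any two such charts are compatible.
\end{lem}
\pf
Let $(x',y')$ be another coordinate system. A change of coordinates on $L$, lifted to
the cotangent bundle, does not affect $\theta'$, $f'$ or $r'$.
So we may assume $x'=x$ on $L$. Then, modulo $I^2$, we have $y'\equiv y$ and
$x'_i\equiv x_i+\sum_j\mu_{ij}(x)y_j$ for some matrix $\mu$.
Since $dy_i\in E^{\vee}$ corresponds to $-\del/\del x_i$, we have $r'-r=\mu$.
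Write $\theta'-\theta=dG$ with $G_{|L}=0$. Then $f'-f=G_{|M}$, and
$\del G/\del y_j\equiv\sum_iy_i\mu_{ij}$ modulo $I^2$.
Hence $\mu$ is symmetric, and $G\equiv\frac12\sum\mu_{ij}y_iy_j$ modulo $I^3$.
\hfill\qed

\vspace{.1in}
These are the charts used in \cite{Bussi}.
So the sheaf $P$ of \S\ref{subsection;perverse} is that of Theorem \ref{thm;B}.

In Theorem \ref{thm;A}, we may replace $X$ by a neighbourhood of $\Cr(f)$,
because the complexes involved are acyclic outside $\Cr(f)$.
After adding a locally constant function, $f$ vanishes on $\Cr(f)$.
We take $S=T^*X$, the zero section $L$, the graph $M\simeq X$ of $df$,
and $\cL=K_{X|Z}$. The cotangent fibration gives a single chart,
with $\sigma=\id$. Hence $P=\phi_f$.

\subsubsection{Derived schemes}

Let $\bZ\to M$ be a closed immersion as in Theorem \ref{thm;C}, with $\dim M=n$.
It is quasi-smooth of virtual codimension $n$.
Put $E^{\vee}=\LL_{\bZ/M}[-1]_{|Z}$, with its natural surjection $\epsilon$ onto
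$J/J^2$. The complex $\LL=\LL_{\bZ|Z}$ is the cone of $\rho^{\top}$.
So $\det\LL=K_M\otimes\det E$, and we use the restriction of $\cL$ to $Z$.

The symplectic form gives a morphism $E\to\LL^{\vee}[1]\simeq\LL$.
Let $\cS$ be the homotopy fibre product of $E$ and $T^{\vee}$ over $\LL$, with the
projections $\se$ and $\sfp$. It is an extension of $E$ by $E^{\vee}$.
A splitting $r$ amounts to a map $c:E\to T^{\vee}$ together with a homotopy between
the two resulting maps $E\to\LL$.
The difference $r'-r$ is the induced homotopy $\mu:E\to E^{\vee}$ between $c$ and $c'$,
for which $c'-c=\rho^{\top}\mu$.

\begin{lem}
\label{lem;derived}
These data admit a critical atlas whose charts are Darboux charts of $\bZ$.
\end{lem}
\pf
We follow the computations of \cite[\S5]{BBJ}, keeping track of the homotopies.
Zariski locally, $M$ has \'etale coordinates $x_j$, and $\bZ$ is the spectrum of a
Koszul algebra $A=\cO_U[\chi_1,\ldots,\chi_n]$, with $\deg\chi_i=-1$ and differential
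$\delta\chi_i=h_i$. Near $Z$, two such models differ by an invertible linear change of
the $\chi_i$, so we may compare charts in one model.

We grade forms by total degree, so that $\deg dx_j=1$, $\deg d\chi_i=0$ and
$\delta d=-d\delta$.
A $(-1)$-shifted symplectic form has a canonical primitive
(\cite[\S5]{BBJ}; see also \cite{Pridham}).
It is represented by a cocycle $f+\alpha$ of degree $0$ in the truncated de Rham complex
$(A\oplus\Omega^1_A,\delta+d)$, normalized by $f_{|Z_{\red}}=0$.
The underlying two-form is $d\alpha$.
By adding a coboundary, we remove the terms $b_id\chi_i$ from $\alpha$. Then
\[
 \alpha=-\sum c_{ji}\chi_i\,dx_j,\qquad \del_jf=\sum_ic_{ji}h_i,
\]
the second equation being the cocycle condition.
We normalize the sign of $\LL^{\vee}[1]\simeq\LL$ so that $d\alpha$ induces the map
$c:E\to T^{\vee}$. Such a representative thus determines a splitting $r$.

A homotopy between two such representatives is a cochain
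\[
 \sum\beta_j\chi_j-\sum m_{ij}\chi_i\,d\chi_j+\sum n_{ijk}\chi_i\chi_j\,dx_k.
\]
Its coboundary has no term in $d\chi_j$ exactly when $\beta_j=\sum_im_{ij}h_i$.
With $\mu=m+m^{\top}$, we then find
\[
 f'-f=\frac12\sum\mu_{ij}h_ih_j,\qquad
 \alpha'-\alpha\equiv-\sum\mu_{ij}\chi_i\,dh_j\pmod J.
\]
The induced homotopy from $d\alpha$ to $d\alpha'$ restricts on $Z$ to
$\frac12\sum\mu_{ij}d\chi_id\chi_j$. Hence $r'-r=\mu$.
This is the compatibility in Definition \ref{df;atlas}.

It remains to make $c$ invertible at a given point $z\in Z$.
By the last computation, we may replace $c$ by $c+\rho^{\top}\mu$ for any
symmetric $\mu$. At $z$, non-degeneracy implies that $c$ induces an isomorphism
$\Cok\rho\to\Cok\rho^{\top}$.
The map $\Image\rho\to\Image\rho^{\top}$ induced by $c+\rho^{\top}\mu$ is given by the
symmetric form $c\rho+\rho^{\top}\mu\rho$ on $T_z/\Ker\rho$.
It is non-degenerate for a suitable $\mu$.
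Once $c$ is invertible, the generators $\sum_ic_{ji}\chi_i$ identify $A$ with the
Koszul algebra of $df$, with its standard symplectic form.
\hfill\qed

\vspace{.1in}
Darboux charts define the d-critical structure of $Z$ \cite[\S6]{BBJ}.
So, after analytification, the sheaf $P$ of \S\ref{subsection;perverse} is that of
Theorem \ref{thm;C}.

\subsection{Specialization to the normal bundle}

In the settings of Theorems \ref{thm;A}, \ref{thm;B} and \ref{thm;C} respectively, put
\[
 \cQ_0=(\Omega_X^{\bullet},df)[n],\qquad
 \cQ_0=R\cH om_{\cO_S}(K_L^{1/2},K_M^{1/2})[n],\qquad
 \cQ_0=\cL.
\]

\begin{prop}
\label{prop;upper}
In each case, $\dim H^k(\cQ_0)\leq\dim H^k(Z,\Kos_E(\cL\otimes\cG))$ for all $k$.
\end{prop}
\pf
Since $Z$ is compact, the jumps of $V^{\beta}\cO_M$ lie in $\frac1m\ZZ$ for some $m$.
Consider the Rees module
\[
 \cR=\bigoplus_{k\in\ZZ}V^{k/m}\cO_M\cdot u^{-k}\subset\cO_M[u,u^{-1}].
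\]
By Lemma \ref{lem;V}, it is a locally finitely generated module over
$\cO_M[u,u^{-m}J]$ with coherent graded pieces.
It has no $u$-torsion, $\cR[u^{-1}]=\cO_M[u,u^{-1}]$, and $\cR/u\cR=\cG$.

Consider the first two cases, and let $i:L\to S$ be the inclusion.
We have $\cQ_0\simeq A_L\otimes Li^*A_M$, where $(A_L,A_M)$ is $(K_X,\cO_M)$ or
$(K_L^{1/2},K_M^{1/2})$. In both cases $(A_L\otimes A_M)_{|Z}=\cL$.
Let $D\to\C_u$ be the deformation of $S$ to the normal bundle of $L$,
pulled back by $u\mapsto u^m$. It has local coordinates $(x,q,u)$ with $y=u^mq$,
and $q=0$ defines an embedding $j:L\times\C_u\to D$.
The module $A_M\otimes\cR$ defines a coherent sheaf on $D$. The complex
$A_L\otimes Lj^*(A_M\otimes\cR)$ is bounded, and its cohomology sheaves are coherent
and supported on $Z\times\C_u$.
By Grauert's theorem, its direct image is a perfect complex on $\C_u$.
The derived fibre at $u\neq0$ is $R\Gamma(\cQ_0)$, and that at $u=0$ is
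$R\Gamma(Z,\Kos_E(\cL\otimes\cG))$. We conclude by semicontinuity.

In the third case, each $V^{\beta}\cO_M$ contains a power of $J$, so it is algebraic by
GAGA. Let $D$ be the deformation of $M$ to the derived normal bundle $\mathbf{E}$ of
$\bZ$ \cite{KR}, pulled back by $u\mapsto u^m$.
Locally it is the derived zero locus of the functions $u^mq_i-h_i$ on
$U\times\mathbb{A}^n_q\times\mathbb{A}^1_u$.
It comes with a quasi-smooth closed immersion $j:\bZ\times\mathbb{A}^1_u\to D$,
locally given by $q=0$, which is the zero section of $\mathbf{E}$ over $u=0$.
The coordinate ring of the classical truncation of $D$ maps onto
$\cO_M[u,u^{-m}J]$. So $\cR$ is a coherent sheaf on $D$, and the direct image of
$\cL\otimes j^*\cR$ is a perfect complex on $\mathbb{A}^1_u$.
Its fibre at $u\neq0$ is $R\Gamma(\bZ,\cL)$.
The restriction of $\cR$ to $u=0$ is the direct image of $\cG$ from the classical
bundle $E=\mathbf{E}\times_{\bZ}Z$.
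By base change, the fibre at $u=0$ is $R\Gamma(Z,\Kos_E(\cL\otimes\cG))$.
We conclude by semicontinuity and GAGA.
\hfill\qed

\subsection{Proof of Theorems \ref{thm;A}, \ref{thm;B} and \ref{thm;C}}

In the three settings, let $\cQ$ be respectively
\[
 \Omega_X^{\bullet}\fl_f[n],\qquad R\cH om_{\cW}(\cM_L,\cM_M)[n],
\]
and Pridham's self-dual quantization of $\cL$ for the canonical primitive of the
symplectic form, in the analytic topology.
In each case $\cQ$ is a cohomologically $\lambda$-complete complex of
$\C\fl$-modules supported on $Z$, and $\cQ\otimes^L_{\C\fl}\C\simeq\cQ_0$.
See \cite[Chapter 1]{KS} for these notions and for the first two cases.
We use the following comparison theorem.

\begin{thm}[Gunningham-Safronov, Pridham]
\label{thm;comparison}
In each case, $\cQ[\lambda^{-1}]\simeq P\otimes_{\Q}\C(\!(\lambda)\!)$ in the derived
category of sheaves on $Z$.
\hfill\qed
\end{thm}

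The first two cases are stated in the introduction of \cite{GS};
the first one builds on Sabbah and Saito \cite{SS}.
The third is the main application in \cite{Pridham}.

The complex $R\Gamma(Z,\cQ)$ is cohomologically complete, and its reduction has finite
dimensional cohomology. Hence each $H^k(Z,\cQ)$ is a finitely generated
$\C\fl$-module \cite[\S1.6]{KS}.
Since $Z$ is compact, its rank is $\dim H^k(Z,P)$ by Theorem \ref{thm;comparison}.
Let $t_k$ be the number of its cyclic torsion summands. Then
\[
 \dim H^k(\cQ_0)=\dim H^k(Z,P)+t_k+t_{k+1}.
\]
On the other hand, Proposition \ref{prop;upper} and Theorem \ref{thm;refined} give
\[
 \dim H^k(\cQ_0)\leq\dim H^k(M,\Gr^F\DR\cN).
\]
This proves (\ref{eq;sandwich}).
In all three theorems $Z$ is of class $\cC$, so the right hand side equals
$\dim H^k(Z,P)$ by Proposition \ref{prop;strict}.
Therefore $t_k=0$ and $\dim H^k(\cQ_0)=\dim H^k(Z,P)$ for all $k$.
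\hfill\qed

\section{A counterexample}

\subsection{A toric threefold}

We read indices modulo $3$. Let $Y$ be the smooth toric threefold whose maximal cones
are $\langle e_1,e_2,e_3\rangle$ and $\langle e_{i+1}-e_i,e_{i+1},e_{i+2}\rangle$ for
$i=1,2,3$. It is the union of $\C^3$, with coordinates $(x_1,x_2,x_3)$, and three
charts with coordinates $(x_i^{-1},x_ix_{i+1},x_{i+2})$.
In each of the latter, $g=x_1x_2x_3$ is the product of the last two coordinates.
So $\Cr(g)$ is the union of the closures $C_i\simeq\mathbb{P}^1$ of the three axes.
The divisors $D_i=\{x_i^{-1}=0\}$ satisfy $D_i\cdot C_j=\delta_{ij}$.

Let $\zeta=e^{2\pi\sqrt{-1}/3}$. Choose Chern forms $\omega_1,\omega_2$ of the line
bundles $\cO(D_1-D_3)$ and $\cO(D_2-D_3)$, and put $\omega=\omega_1+\zeta\omega_2$.
Its integrals over $C_1,C_2,C_3$ are $1,\zeta,\zeta^2$.

\begin{lem}
\label{lem;toric}
The space $H^k:=H^{k-3}(\Cr(g),\phi_g)\otimes\C$ has dimension $2$ for $k=2,4$, and
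vanishes otherwise. The cup product $\omega:H^2\to H^4$ is not surjective, but
$\omega H^2+\overline{\omega}H^2=H^4$.
\end{lem}
\pf
Let $\cH^k$ be the cohomology sheaves of $\phi_g[-3]$, and let $o$ be the origin.
The Milnor fibre is homotopy equivalent to a two-torus at $o$, and to a circle at the
other points of $\Cr(g)$. The three vanishing circles generate the first homology of
the torus. As $C_i\setminus\{o\}$ is simply connected, we obtain $\cH^3=\Q_o$ and an
exact sequence
\[
 0\longrightarrow\cH^2\longrightarrow\bigoplus_i\Q_{C_i}\longrightarrow\Q_o
 \longrightarrow0.
\]
The other $\cH^k$ vanish. We choose the trivializations so that they are permuted by
the cyclic symmetry of $(Y,g)$.
Then $H^0(\cH^2)$ is a plane in $\Q^3$, $H^1(\cH^2)=0$ and $H^2(\cH^2)=\Q^3$.
So $\dim H^2=2$, and $\dim H^4=2$ by self-duality.
Hence the differential $H^0(\cH^3)\to H^2(\cH^2)$ is injective, and $H^3=0$.

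The only plane and the only line in $\Q^3$ which are stable under cyclic permutation
are $\{\sum a_i=0\}$ and $\Q(1,1,1)$. Therefore
\[
 H^2=\Bigl\{a\in\C^3\,\Big|\,\sum a_i=0\Bigr\},\qquad H^4=\C^3/\C(1,1,1).
\]
The class $\omega$ acts by coordinatewise multiplication by $(1,\zeta,\zeta^2)$.
Both spaces have the basis $a^+=(1,\zeta,\zeta^2)$, $a^-=(1,\zeta^2,\zeta)$.
We find $\omega a^+=a^-$, $\omega a^-=0$ and $\overline{\omega}a^-=a^+$.
\hfill\qed

\subsection{Proof of Theorem \ref{thm;counter}}

Let $\gamma_1,\gamma_2$ be cocycles defining the two line bundles.
The cocycle $(2\pi\sqrt{-1})^{-1}(\log\gamma_1+\zeta\log\gamma_2)$ defines a holomorphic
principal bundle $\pi:X\to Y$ under the elliptic curve $\C/\ZZ[\zeta]$.
The Chern connections give an invariant $(1,0)$-form $w$ on $X$, non-zero along the
fibres, with $dw=\pi^*\omega$. Put $f=g\circ\pi$.
Its critical set is the union of the three compact surfaces $\pi^{-1}(C_i)$.

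Write $\mathcal{A}^{\bullet}$ for smooth forms.
The cohomology of $\Omega_X^{\bullet}\fl_f$ is that of
$(\mathcal{A}^{\bullet}(X)\fl,\ \delbar+\lambda\del+df)$.
The invariant forms constitute the subcomplex
$\mathcal{A}^{\bullet}(Y)\fl\otimes\bigwedge(w,\overline{w})$.
The inclusion of invariant forms is a quasi-isomorphism for $\delbar$, as one sees
locally on $Y$ by the K\"unneth formula. Filtering by the holomorphic degree and by the
powers of $\lambda$, we see that it is one for the whole differential.
Moreover,
\[
 (\delbar+\lambda\del)w=\omega,\qquad
 (\delbar+\lambda\del)\overline{w}=\lambda\overline{\omega}.
\]

Put $\mathsf{H}^k=H^k(Y,\Omega_Y^{\bullet}\fl_g)$.
By Theorem \ref{thm;A} and Lemma \ref{lem;toric}, these modules are free of rank $2$
for $k=2,4$, and vanish otherwise.
Filter the subcomplex by the degree in $w,\overline{w}$.
The first page of the spectral sequence is
$\mathsf{H}^{\bullet}\otimes\bigwedge(w,\overline{w})$,
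and the later differentials vanish by parity. Hence
\[
 N=\mathsf{H}^4\big/\bigl(\omega\mathsf{H}^2+\lambda\overline{\omega}\mathsf{H}^2\bigr)
\]
is a submodule of $H^4(X,\Omega_X^{\bullet}\fl_f)$.

After inverting $\lambda$ and rescaling the $(p,q)$-forms by $\lambda^{-p}$, the
differential on $Y$ becomes $d+\lambda^{-1}dg$. So $\omega$ and $\overline{\omega}$ act,
up to a power of $\lambda$, by the cup products with their classes.
These commute with the isomorphism of Theorem \ref{thm;comparison}.
By Lemma \ref{lem;toric}, $N[\lambda^{-1}]=0$, and the determinant of
$\omega:\mathsf{H}^2\to\mathsf{H}^4$ is zero.
In particular, $\omega$ is not surjective modulo $\lambda$, so that
$N/\lambda N\neq0$.
Thus $H^4(X,\Omega_X^{\bullet}\fl_f)$ has non-zero torsion, and the
$E_1$-degeneration fails.
\hfill\qed

\end{document}
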